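\documentclass{article}
\usepackage{natbib,amsmath,amssymb,amsthm,booktabs}
\usepackage[margin=1in]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{example}{Example}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\ind}[1]{\mathbf{1}[#1]}
\newcommand{\m}[1]{\lVert #1\rVert}

\title{On Robust Equilibria with Unrestricted Type Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\cite{KM97} call an equilibrium robust if it survives every improbable departure from common knowledge of payoffs, and \cite{OT20} characterize the robust equilibria of generic binary-action supermodular games. A characterization for arbitrary finite games has remained open. We show that no effective one exists: it is undecidable whether a given strict Nash equilibrium of a six-player game is robust. The non-robust equilibria are not even recursively enumerable, and the size of the perturbations that a robust equilibrium tolerates has no computable lower bound. Our result parallels an observation of \cite{IIM24}, that free variables over unrestricted ranges express conditional independence and thereby make a probability logic undecidable. In a game, a choice that does not affect its owner's payoff can serve as such a variable.
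\end{abstract}

\section{Introduction and Motivation}

A game of complete information treats the payoffs as common knowledge. Since this is an idealization, one would like to know which predictions depend on it. \cite{KM97} made the question precise. An equilibrium is \emph{robust} if every incomplete information game in which the players very probably have the given payoffs, and know that they do, has an equilibrium with nearly the same behavior. Even strict equilibria can fail this test.

\begin{example}[Contagion]\label{ex:contagion}
Each of two players either abstains, for a payoff of $0$, or picks a phase in $\mathbb{Z}_3$. Phase $k$ pays $1$ if the other player picks $k-1$, and $-1$ otherwise. Joint abstention is a strict equilibrium. Now draw $\tau\in\mathbb{N}$ with probability $\xi(1-\xi)^\tau$. Of the numbers $\tau$ and $\tau+1$, tell the even one to the first player and the odd one to the second. Suppose that a player who is told $0$ is committed to phase $0$. A player who is told $k\geq 1$ faces $k-1$ with probability $1/(2-\xi)>1/2$, so by induction he picks phase $k \bmod 3$. A commitment of probability $\xi$ has eliminated abstention everywhere.
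\end{example}

Which equilibria are robust? \cite{KM97} showed that it suffices to be the unique correlated equilibrium, or to be $\mathbf{p}$-dominant with $\sum_i p_i<1$. Further sufficient conditions use potential functions and their generalizations \citep{Ui01,MU05,OT09}. \cite{OT20} proved a converse for generic supermodular games with two actions per player: there, the robust profiles are exactly the monotone potential maximizers. To our knowledge, no necessary and sufficient condition is known for general finite games, and it has not been known whether robustness is decidable. Each of the conditions just listed is a first-order statement about finitely many real numbers, so one might hope for a general answer of the same kind.

A parallel with probability logic suggests otherwise. \cite{IIM24} study languages that are decidable when the random variables have a fixed finite range. They observe that decidability is lost once free variables run over ranges of unrestricted size. The reason is that such variables express conditional independence, whose implication problem is undecidable \citep{Li23}. Robustness has a similar shape. Whether one finite perturbation has a nearby equilibrium is a question of real algebra, but the definition quantifies over type spaces of every size. A game can also supply the free variables.

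\begin{example}[Labels as free variables]\label{ex:labels}
Player 3 picks a \emph{label} in $\{0,1\}$, which has no effect on his payoff. Players 1 and 2 may each bet on a value of the label, paying $2/3$ and receiving $1$ if they are right. Every map from player 3's types to labels is used in some equilibrium. Suppose that the types satisfy the conditional independence statements
\[
\prob(t_3\mid t_1,t_2)=\prob(t_3\mid t_1)=\prob(t_3\mid t_2).
\]
Then no equilibrium has the two bettors backing different values. Suppose instead that two of their types meet with positive probability, and give some set of player 3's types probabilities above $2/3$ and below $1/3$ respectively. Then labeling that set by $1$ yields an equilibrium in which they do back different values. So a fixed finite game can test an approximate independence statement, for all events and all type spaces at once.
\end{example}

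We combine these two examples to prove that robustness is undecidable (Theorem~\ref{thm:main}). The two payoffs in Example~\ref{ex:contagion} never have a positive sum, so the contagion cannot afford any systematic loss. We let it pay off only when certain tests, built from labels and bets, are passed. Type spaces that pass the tests must look locally like the grid $\mathbb{Z}^2$, and the players' actions must tile that grid.

Two difficulties prevent a direct appeal to Li's theorem. First, the tests need only be passed with probability tending to one. We therefore reduce from the domino problem \citep{Berger66}, whose negative instances have finite obstructions. Second, perturbed types may have arbitrary payoffs, so they can react to the labels and rearrange the very structure being tested. We handle this with tests that depend only on the labels and the type space, together with a minimax choice of labels (Lemma~\ref{lem:minimax}).

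Several ingredients are borrowed. Example~\ref{ex:contagion} is a variant of constructions by \cite{Rub89} and \cite{KM97}. Betting is a classical test of disagreement \citep{SG83}. Type spaces built from group actions appear in \cite{Simon03} and \cite{Hellman14}. Recovering a grid from two commuting maps is standard in reductions from the domino problem \citep{BGG97}.

\section{Preliminaries}

\subsection{Games and elaborations}

A \emph{game} has finitely many players $i$, finite action sets $A_i$, and rational payoffs $g_i$ on $A=\prod_i A_i$. The next two definitions follow \cite{KM97}.

\begin{definition}[Elaboration]
An \emph{elaboration} of a game consists of a countable set $\Omega$ of states, a prior $\prob$, bounded payoffs $u_i:A\times\Omega\to\mathbb{R}$, and for each player a partition of $\Omega$ into \emph{types} of positive probability. We write $t_i$ for the type of player $i$. A type of $i$ is \emph{normal} if $u_i(\cdot,\omega)=g_i$ at each of its states $\omega$. In an \emph{$\varepsilon$-elaboration}, the probability that some player's type is not normal is $\varepsilon$.
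\end{definition}

An \emph{equilibrium} of an elaboration assigns to each type a mixed action that is a best response, given that type. Players randomize independently.

\begin{definition}[Robustness]
A profile $a^*\in A$ is \emph{robust} if for every $\delta>0$ there is $\bar\varepsilon>0$ such that every $\varepsilon$-elaboration with $\varepsilon\le\bar\varepsilon$ has an equilibrium in which $a^*$ is played with probability at least $1-\delta$.
\end{definition}

An elaboration is \emph{canonical} if each type that is not normal has a strictly dominant action. Some authors quantify only over canonical elaborations \citep{Ui01}. Our results cover both conventions.

\subsection{Tilings}

Put $e_0=(0,0)$, $e_1=(1,0)$ and $e_2=(0,1)$.

\begin{definition}
A \emph{tile set} is a nonempty finite set $D$ with two relations $D_1,D_2\subseteq D\times D$. A \emph{tiling} of $B\subseteq\mathbb{Z}^2$ is a map $u:B\to D$ such that $(u(v),u(v+e_j))\in D_j$ whenever $j\in\{1,2\}$ and $v,v+e_j\in B$. A triple $(d_0,d_1,d_2)\in D^3$ is \emph{legal} if $(d_0,d_1)\in D_1$ and $(d_0,d_2)\in D_2$.
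\end{definition}

By compactness, $D$ tiles the plane iff it tiles the $n\times n$ square for every $n$.

\begin{theorem}[\citealt{Berger66}]\label{thm:berger}
It is undecidable whether a given tile set tiles the plane.
\end{theorem}

The tile sets that fail to tile the plane are recursively enumerable, so those that tile it are not.

\section{Complexity of Robustness}

This section proves the following result.

\begin{theorem}\label{thm:main}
From a tile set $D$ one can compute a six-player game $G_D$ with a strict Nash equilibrium $a^*$, such that $a^*$ is robust iff $D$ does not tile the plane. Hence robustness is undecidable. The same holds if robustness is defined using only canonical elaborations, or only finite ones.
\end{theorem}

We first describe the game, and then prove the two directions as Propositions~\ref{prop:contagion} and~\ref{prop:robust}.

\subsection{The game}

There are two \emph{leaders} $L_0,L_1$ and four \emph{followers} $X,Y,R,R'$. Let $I=\{0,1,2\}$. In the intended type space, $X$ stands at a point $v$ of the grid and $Y$ stands at $v+e_s$. Among the followers, only $R$ and $R'$ know the direction $s\in I$.

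Each action is a tuple of \emph{components}. Every component has a default value $\circ$, which pays $0$. A player's payoff is the sum of the payoffs of his components. The payoff of a component depends only on its own value and on the \emph{other} players' actions, so a best response optimizes each component separately. The profile $a^*$ sets every component to $\circ$.

\paragraph{Phases.} Each leader may pick a \emph{phase} $k\in\mathbb{Z}_3$. It pays $1$ if the other leader's phase is $k-1$ and the followers' actions are \emph{valid}, as defined below. Otherwise it pays $-1$. Let $O$ be the event that at least one leader picks a phase.

\paragraph{Entries and prompts.} Each follower may \emph{enter} with a \emph{color}. The colors of $X$ are the triples in $D^3$, those of $Y$ are the tiles in $D$, and those of $R$ and $R'$ are the directions in $I$. An entry of $X$ or $Y$ also carries a \emph{label} in $D$, and an entry of $R'$ carries a label in $I$.

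The leader $L_0$ has one further component, a \emph{prompt}, which names a color for each follower. Every prompt pays $-1$. An entry pays
\[
2\cdot\ind{\text{there is a prompt, and it names this color for this follower}}-\ind{\text{not }O}.
\]
In particular, a label has no effect on its owner's payoff.

\paragraph{Bets.} The remaining components are \emph{bets}. A non-default value of a bet pays $\ind{\text{it wins}}$ minus a price. A \emph{flag} is a bet with a single non-default value, ``raised.'' The bets are listed in Table~\ref{tab:bets}.

In the table, $Z$ ranges over $\{X,Y\}$, the letters $s,p,q$ range over $I$, and $w$ ranges over words in $I$ of length at most $2$. For the empty word, $Z[\,]$ denotes the label of $Z$, or $\circ$ if $Z$ does not enter. The report $Z[wp]$ is held by whichever of $X,Y$ does not hold $Z[w]$. Thus $X$ holds $Y[1]$, $Y$ holds $Y[10]$, and $X$ holds $Y[102]$.

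\begin{table}[h]\centering
\begin{tabular}{@{}lllll@{}}\toprule
Bet & Holder & Value & Wins when & Price\\ \midrule
balance flag $s$ & each of $X,Y$ & raised & the color of $R$ is $s$ & $1/4$\\
echo & $R$ & $p\in I$ & the label of $R'$ is $p$ & $2/3$\\
echo flag $p$ & $X$ & raised & the echo is $p$ & $1/5$\\
report $Z[wp]$ & see text & $d\in D$ & $Z[w]=d$ and the echo is $p$ & $1/5$\\
guess $Z\langle p,q\rangle$ & $Z$ & $d\in D$ & $Z[p]=d$ and the echo is $q$ & $\ind{\text{not }O}$\\ \bottomrule
\end{tabular}
\caption{The bets of $G_D$.}\label{tab:bets}
\end{table}

\begin{definition}[Alarm and validity]
There is an \emph{alarm} if all three echo flags are raised and at least one of the following holds:
\begin{itemize}
\item[(A1)] for some $Z,p,q$, the echo is $q$, the report $Z[p]$ is not $\circ$, and $Z\langle p,q\rangle\neq Z[p]$;
\item[(A2)] the reports $Y[102]$ and $Y[201]$ are different, and neither is $\circ$.
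\end{itemize}
The followers' actions are \emph{valid} if all of the following hold:
\begin{itemize}
\item all four followers enter, and $R$ and $R'$ have the same color $s$;
\item the color $(d_0,d_1,d_2)$ of $X$ is legal, and the color of $Y$ is $d_s$;
\item all six balance flags are raised, and there is no alarm.
\end{itemize}
\end{definition}

Informally, (A1) tests that what one follower knows about a label is in turn known to the other, and (A2) tests that two paths around a cell of the grid end at the same place. Note that an alarm involves no colors. This is why directions are signaled a second time, through the label of $R'$ and its echo.

When the other players follow $a^*$, every non-default value of every component has negative payoff. So $a^*$ is a strict Nash equilibrium.

\subsection{Contagion along a tiling}

\begin{proposition}\label{prop:contagion}
Let $0<\xi<1$ and $n>4/\xi$, and suppose that $D$ tiles the $n\times n$ square. Then $G_D$ has a finite canonical $\varepsilon$-elaboration, with $\varepsilon\le3\xi$, in which every equilibrium plays $a^*$ with probability $0$.
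\end{proposition}

\begin{proof}
Regard the tiling as a map $u$ on the torus $\mathbb{Z}_n^2$. The triple $(u(v),u(v+e_1),u(v+e_2))$ is legal for all but at most a fraction $2/n$ of the points $v$.

A state is a tuple $(\tau,v,s,\beta)$ with independent coordinates. The \emph{level} $\tau\in\{0,\dots,M\}$ has probability proportional to $(1-\xi)^\tau$, where $M$ is large enough that $\prob(\tau=0)\le2\xi$. The point $v\in\mathbb{Z}_n^2$ and the direction $s\in I$ are uniform, and the bit $\beta$ equals $1$ with probability $\xi$. The followers' types and \emph{intended colors} are as follows.
\begin{center}
\begin{tabular}{@{}llll@{}}\toprule
 & $X$ & $Y$ & $R$ and $R'$\\ \midrule
Type & $(\tau,v)$ & $(\tau,v+e_s)$ & $(\tau,s)$\\
Intended color & $(u(v),u(v+e_1),u(v+e_2))$ & $u(v+e_s)$ & $s$\\ \bottomrule
\end{tabular}
\end{center}
The leader $L_i$ learns his \emph{index}, the unique $k\in\{\tau,\tau+1\}$ with $k\equiv i\pmod 2$. In addition $L_0$ learns $\beta$, and when $\beta=1$ he learns the whole state.

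If $\beta=1$ or his index is $0$, then $L_0$ has a strictly dominant action. It is to pick phase $k\bmod3$, and to prompt the intended colors if $\beta=1$ and not to prompt otherwise. All other types are normal, so $\varepsilon\le3\xi$. Normal types never prompt.

Fix an equilibrium. We show by induction that every leader with index $k$ picks phase $k\bmod 3$, which proves the proposition. This holds for $k=0$. Assume it for $k=\tau\le M$, and consider the states of level $\tau$.

\emph{The followers enter.} Each follower knows the level, and so is certain of $O$. His intended color is determined by his type and pays $2\xi$ in expectation. Every other color pays $0$, as does $\circ$. So he enters with the intended color. Each type of $X$ or $Y$ gives each direction probability $1/3>1/4$, so all balance flags are raised.

\emph{There is no alarm.} The type $(\tau,s)$ of $R$ echoes $p$ only if the same type of $R'$ picks label $p$ with probability at least $2/3$. So each direction has at most one non-default echo. If some $p\in I$ is never echoed at this level, then echo flag $p$ is never raised, and there is no alarm.

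Otherwise each $p$ is echoed in exactly one direction $s(p)$. Write $h_p=e_{s(p)}$. Given the echo $p$, the type of $X$ at $v$ faces only the type of $Y$ at $v+h_p$, and conversely. Call $d$ the \emph{favorite} of a type if that type picks label $d$ with probability greater than $1/2$.

A report $Z[p]=d$ must win with probability at least $1/5$, and the direction $s(p)$ has probability $1/3$. So the type faced in that direction picks label $d$ with probability at least $3/5$, and $d$ is its favorite. A longer report $Z[wp]=d$ is made only if the type faced in direction $s(p)$ makes the report $Z[w]=d$ with positive probability. It follows that at the point $v$, a non-default value of either $Y[102]$ or $Y[201]$ is the favorite of the type of $Y$ at $v+h_1-h_0+h_2$. This excludes (A2).

For (A1), fix a type of $Z$. When the echo is $q$ it faces a single type, whose report $Z[p]$ takes at most one non-default value $d$. Suppose that the echo $q$ and the report $Z[p]=d$ occur together with positive probability. Guesses are free at this level, so the guess $d$ has positive expected payoff, while every other value pays $0$. Hence $Z\langle p,q\rangle=d$ with certainty. This excludes (A1).

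\emph{The next leader picks his phase.} We have shown that at level $\tau$ the followers' actions are valid for all but a fraction $2/n$ of the points $v$. A normal leader with index $\tau+1$ knows nothing about $v$, and gives level $\tau$ probability at least $1/(2-\xi)$. So phase $\tau+1\bmod 3$ pays him at least
\[
\frac{2(1-2/n)}{2-\xi}-1>0.
\]
Any other phase pays $-1$ at level $\tau$, and therefore has negative expected payoff. A leader who is not normal picks the required phase by construction.
\end{proof}

\subsection{Robustness without a tiling}

\begin{proposition}\label{prop:robust}
If $D$ does not tile the $n\times n$ square for some $n$, then $a^*$ is robust.
\end{proposition}

Suppose that $a^*$ is not robust. Then there are $\delta>0$ and a sequence of $\varepsilon_j$-elaborations, with $\varepsilon_j\to0$, in which every equilibrium departs from $a^*$ with probability greater than $\delta$. We will construct a tiling of the $n\times n$ square.

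\subsubsection{Passing to the limit}

Give each player an independent uniform \emph{randomizer}, so that any strategy is a function of his type and his randomizer. From now on every event, function and strategy is a sequence, with one term for each elaboration. Fix a nonprincipal ultrafilter on $\mathbb{N}$, and let $\m{E}$ be the limit of the probabilities of $E$ along it. This is finitely additive, which is all we use. Call $E$ \emph{null} if $\m{E}=0$, and write ``a.e.''\ for ``outside a null event.'' Expectations are likewise taken in the limit.

An \emph{$i$-event} is an event determined by the type and randomizer of player $i$. An event is \emph{public} if, for each of the four followers, it agrees a.e.\ with an event determined by that follower's type alone. We call the latter event his \emph{version} of it. Public events are closed under Boolean operations.

Normal types optimize each component, the other types form a null event, and the payoffs of $G_D$ are bounded. So in any equilibrium, every component has \emph{no regret}: if its holder $i$ changes it on an $i$-event, to a value determined by his type, then its expected payoff in $G_D$ does not increase.

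A \emph{labeling} $\lambda$ assigns a label to each type of $X$, $Y$ and $R'$. A \emph{$\lambda$-equilibrium} is an equilibrium in which the normal types of these players use the labels $\lambda$ whenever they enter.

\begin{lemma}\label{lem:eq}
For every labeling $\lambda$ there is a $\lambda$-equilibrium. In every $\lambda$-equilibrium:
\begin{itemize}
\item[(a)] The followers' actions are valid a.e.\ on $O$.
\item[(b)] The event $O$ is public. The colors of $Y$, $R$ and $R'$ agree a.e.\ on $O$ with functions $c(t_Y)$, $\sigma(t_R)$ and $\sigma'(t_{R'})$ of their types.
\item[(c)] For $Z\in\{X,Y\}$, every $Z$-event $H$ and every $s\in I$, we have $\m{H\cap O\cap\{\sigma=s\}}\ge\frac14\m{H\cap O}$.
\item[(d)] $\m{O}\ge\delta$.
\end{itemize}
\end{lemma}

\begin{proof}
Forbid the normal types to use labels other than $\lambda$. The remaining strategy profiles form a countable product of simplices, on which each type's expected payoff is continuous by dominated convergence. The fixed point theorem of \cite{Glicksberg52} gives an equilibrium of this restricted game. Labels do not affect the payoffs of their normal owners, so it is also an equilibrium of the unrestricted game.

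(a) By no regret, each leader's phase has nonnegative expected payoff. The two phases cannot both pay $1$, since that would require $2\equiv0\pmod3$. So their payoffs always sum to at most $0$. They sum to at most $-1$ if $O$ holds and the followers' actions are not valid. That event is therefore null.

(b) By no regret, prompts are null. An entry outside $O$ then pays $-1$ a.e., so such entries are null as well. Together with (a), this shows that each follower enters exactly on $O$, up to a null event.

Now let $f$ be a finite-valued function of the type and randomizer of $i$. Suppose that $f$ agrees a.e.\ with a function $g$ of the other players' actions. Let $\hat f(t_i)$ be the most likely value of $f$ given $t_i$. Conditioning on the state and the other randomizers fixes $g$, and shows that $\prob(f\ne g)\ge\prob(f\neq\hat f)$. So $f=\hat f(t_i)$ a.e.

Apply this to the indicator of each follower's entry, which agrees a.e.\ with the indicator of $O$. Apply it also to the colors of $Y$, $R$ and $R'$, each of which is determined a.e.\ by the other players' actions, by (a). This gives (b), where $c,\sigma,\sigma'$ take arbitrary non-default values on types that do not enter.

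(c) The balance flag $s$ of $Z$ is raised a.e.\ on $O$. The inequality says that $Z$ gains nothing by lowering it on the intersection of $H$ with his version of $O$.

(d) Outside $O$ there are a.e.\ no entries, so the balance flags and the echo a.e.\ fail to win there. Their prices are positive and the complement of $O$ is public. By no regret, they equal $\circ$ a.e.\ outside $O$. Every other bet needs a non-default echo in order to win, and has a positive price outside $O$, so the same argument applies to it. Thus $a^*$ is played a.e.\ outside $O$, and $\m{O}\geq\delta$ by the choice of the elaborations.
\end{proof}

\subsubsection{Choosing the labels}

One equilibrium tests only one labeling, and a different labeling may lead to entirely different colors. We need an event on which the colors are fixed and many tests are passed. The next definition makes no mention of colors, and so it can be compared across equilibria.

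\begin{definition}\label{def:pass}
A \emph{response} to a labeling $\lambda$ is a choice of strategies for the echo, the echo flags, the reports and the guesses. Wins and alarms are evaluated as though $X$, $Y$ and $R'$ always entered with the labels $\lambda$. A public event $W$ \emph{passes} $\lambda$ if some response satisfies the following:
\begin{itemize}
\item[(i)] alarms are null on $W$;
\item[(ii)] the echo, the echo flags and the reports have no regret for changes made within the holder's version of $W$.
\end{itemize}
\end{definition}

In a $\lambda$-equilibrium the event $O$ passes $\lambda$, by Lemma~\ref{lem:eq}. Three further facts follow from the definition.
\begin{itemize}
\item Whether $W$ passes $\lambda$ depends only on the values of $\lambda$ a.e.\ on $W$.
\item If $W$ passes $\lambda$, then so does every public subset of $W$.
\item If $W_1$ and $W_2$ pass $\lambda$, then so does $W_1\cup W_2$.
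\end{itemize}
For the last fact, let each follower use the first response on his version of $W_1$, and the second response elsewhere. Then a.e.\ all followers use the first response on $W_1$ and the second on $W_2\setminus W_1$. Any change of a bet splits into its parts on these two public events.

\begin{lemma}\label{lem:minimax}
For every $\eta>0$ there is a labeling $\lambda$ with the following property. In any $\lambda$-equilibrium, and for \emph{every} labeling $\mu$, some public $W\subseteq O$ passes $\mu$ and satisfies $\m{O\setminus W}\le2\eta$.
\end{lemma}

\begin{proof}
Let $m(\lambda)$ be the supremum of $\m{W}$ over public events $W$ that pass $\lambda$, and let $m^*=\inf_\lambda m(\lambda)$. Choose $\lambda$ with $m(\lambda)\le m^*+\eta$, and fix a $\lambda$-equilibrium.

Given $\mu$, let $\mu'$ be the labeling in which each of $X,Y,R'$ follows $\mu$ on his version of $O$ and follows $\lambda$ elsewhere. Some $W'$ passes $\mu'$ with $\m{W'}\ge m^*-\eta$. Then $W'\setminus O$ passes $\lambda$. Since $O$ also passes $\lambda$, so does $W'\cup O$. Hence
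\[
\m{O\setminus W'}=\m{W'\cup O}-\m{W'}\le(m^*+\eta)-(m^*-\eta)=2\eta.
\]
The event $W=W'\cap O$ passes $\mu'$, and therefore passes $\mu$.
\end{proof}

Let $N$ be the number of words over $I$ of length at most $4n$. Apply Lemma~\ref{lem:minimax} with $\eta<\delta/(2N)$, fix a $\lambda$-equilibrium, and take $O,c,\sigma,\sigma'$ from Lemma~\ref{lem:eq}.

Let $f$ be a $D$-valued function of the type of one of $X,Y$. Define $T_sf$ to be the function of the \emph{other} one's type that gives the most likely value of $f$, conditional on that type and on $\sigma=s$. Ties and undefined cases are settled arbitrarily. For words $w$ over $I$, define $c_w$ by starting from $c$ at the empty word and putting $c_{ws}=T_sc_w$. So $c_w$ is a function of $t_Y$ when $|w|$ is even, and of $t_X$ when $|w|$ is odd.

Let $\mu_w$ be a labeling in which $R'$ uses $\sigma'$, the player whose type determines $c_w$ uses $c_w$, and the remaining player uses a constant. Intersect the events that Lemma~\ref{lem:minimax} supplies for the $N$ labelings $\mu_w$ with $|w|\le4n$. We obtain a public event $V\subseteq O$ that passes all of these labelings, with
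\[
\m{V}\ge\delta-2N\eta>0.
\]

\subsubsection{Recovering the grid}

Write $V_s=V\cap\{\sigma=s\}$. Since $V$ is public, Lemma~\ref{lem:eq}(c) gives
\begin{equation}\label{eq:balance}
\m{H\cap V_s}\ge\tfrac14\m{H\cap V}\qquad\text{for every $X$-event or $Y$-event $H$.}
\end{equation}
Call a $D$-valued function $f$ of $t_X$ or of $t_Y$ \emph{known} if $f=T_sf$ a.e.\ on $V_s$, for each $s\in I$. We use three simple facts.
\begin{itemize}
\item[(K1)] \emph{If $f$ agrees a.e.\ on $V_s$ with some function of the other player's type and randomizer, then $f=T_sf$ a.e.\ on $V_s$.} Indeed, at every type in that player's version of $V$, the prediction $T_sf$ minimizes the probability of an error with $\sigma=s$.
\item[(K2)] \emph{An $X$-event or $Y$-event that is null on $V_s$ is null on $V$.} This is immediate from \eqref{eq:balance}.
\item[(K3)] \emph{If known functions $f,f'$ of the same player's type satisfy a relation a.e.\ on $V$, then so do $T_sf,T_sf'$.} They satisfy it a.e.\ on $V_s$, and (K2) applies.
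\end{itemize}

\begin{lemma}\label{lem:known}
Let $f=c_w$ with $|w|\le4n$, and suppose that $f$ is known.
\begin{itemize}
\item[(a)] For every $p\in I$, the function $T_pf$ is known.
\item[(b)] If $|w|$ is even and $T_0T_1f$ and $T_0T_2f$ are known, then $T_2T_0T_1f=T_1T_0T_2f$ a.e.\ on $V$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a response witnessing that $V$ passes $\mu_w$, and let $Z$ be the player whose label is $f$. All equalities in this proof hold a.e.\ on $V$ unless another event is named.

The label of $R'$ is $\sigma'=\sigma$. Where the echo differs from $\sigma$ it pays at most $0$, whereas $\sigma$ would pay $1/3$. By no regret, the echo equals $\sigma$. Next let $H$ be the event that echo flag $p$ is not raised. By \eqref{eq:balance}, raising it on $H\cap V$ gains at least $(\frac14-\frac15)\m{H\cap V}$. So all three echo flags are raised. As alarms are null on $V$, both (A1) and (A2) are null on $V$.

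We claim that if $Z[w']=g$ for a word $w'$ of length at most $2$ and a known function $g$, then $Z[w'p]=T_pg$. Let $H=\{Z[w'p]\ne T_pg\}$, which is an event of the holder of this report. When the echo is $p$ we have $Z[w']=T_pg$. So on $H\cap V$ the report a.e.\ fails to win, and pays at most $0$. Changing it to $T_pg$ there would pay at least $(\frac14-\frac15)\m{H\cap V}$, by \eqref{eq:balance}. By no regret, $H\cap V$ is null, which proves the claim.

In particular $Z[p]=T_pf$. Since (A1) is null, the guess $Z\langle p,q\rangle$ equals $T_pf$ a.e.\ on $V_q$, for each $q$. By (K1), $T_pf$ is known. This proves (a).

In case (b) we have $Z=Y$. Applying the claim three times along each word gives $Y[102]=T_2T_0T_1f$ and $Y[201]=T_1T_0T_2f$. These are equal because (A2) is null.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:robust}]
Let $(d_0,d_1,d_2)$ be the color of $X$ in the fixed $\lambda$-equilibrium. By validity, $c=d_s$ a.e.\ on $V_s$. So $c$ is known, by (K1), and $T_sc=d_s$ a.e.\ on $V$, by (K2). By induction and Lemma~\ref{lem:known}(a), every $c_w$ with $|w|\le4n$ is known.

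Put $S_j=T_0T_j$ for $j\in\{1,2\}$. The color of $X$ is legal, so $(T_0c,T_jc)\in D_j$ a.e.\ on $V$. Apply $T_0$ to this pair, using (K3). We have $T_0T_0c=T_0c=c$ a.e.\ on $V_0$, and hence $T_0T_0c=c$ a.e.\ on $V$, by (K2). Therefore
\begin{equation}\label{eq:base}
(c,S_jc)\in D_j\quad\text{a.e.\ on }V,\qquad j\in\{1,2\}.
\end{equation}
By Lemma~\ref{lem:known}(b) and (K3), we also have
\begin{equation}\label{eq:commute}
S_1S_2c_w=S_2S_1c_w\quad\text{a.e.\ on }V,\qquad\text{whenever $|w|$ is even and }|w|\le4n-4.
\end{equation}

For $0\le a,b<n$, define $u(a,b)=S_1^aS_2^bc$, which is a function of $t_Y$. Apply $S_1^aS_2^b$ to the pairs in \eqref{eq:base}, using (K3), and reorder the factors using \eqref{eq:commute} and (K3). All the words involved have length at most $4n$. We find that a.e.\ on $V$,
\[
(u(a,b),u(a+1,b))\in D_1\quad\text{and}\quad(u(a,b),u(a,b+1))\in D_2
\]
whenever the points concerned lie in the square. These are finitely many conditions, and $V$ is not null. So in some elaboration, some type of $Y$ satisfies them all. At that type $u$ is a tiling of the $n\times n$ square, contrary to the hypothesis.
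\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $D$ tiles the plane, then Proposition~\ref{prop:contagion} applies for every $\xi$. So $a^*$ is not robust, and this is witnessed by finite canonical elaborations. Otherwise $D$ fails to tile some square, and Proposition~\ref{prop:robust} shows that $a^*$ is robust to all elaborations. Undecidability follows from Theorem~\ref{thm:berger}.
\end{proof}

\section{Conclusion}

Theorem~\ref{thm:main} limits what any general theory of robustness can achieve. Uniqueness of correlated equilibrium, $\mathbf{p}$-dominance, and the existence of a suitable potential can all be written as sentences about the ordered field of real numbers. That theory is decidable \citep{Tarski51}, so no refinement of this kind can be exact. There is also an analogue of the non-axiomatizability result of \cite{IIM24}, because the tile sets that tile the plane are not recursively enumerable.

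\begin{corollary}
No algorithm translates each game and strict equilibrium into a first-order sentence about the real field that is true exactly when the equilibrium is robust. No sound, recursively axiomatized proof system establishes every true statement of non-robustness.
\end{corollary}

Nor does knowing that an equilibrium is robust tell us how small the perturbations must be.

\begin{corollary}
No algorithm assigns to each game and strict equilibrium $a^*$ a rational $\bar\varepsilon\in(0,1)$ with the following guarantee: if $a^*$ is robust, then every $\varepsilon$-elaboration with $\varepsilon\le\bar\varepsilon$ has an equilibrium that plays $a^*$ with positive probability.
\end{corollary}

\begin{proof}
Given $D$, compute $\bar\varepsilon$ for $G_D$, and take $n>12/\bar\varepsilon$. Suppose that $D$ tiles the $n\times n$ square. Then Proposition~\ref{prop:contagion}, with $\xi=\bar\varepsilon/3$, shows that $a^*$ is not robust, so $D$ tiles the plane. The converse is trivial. Checking this one square would therefore decide the domino problem.
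\end{proof}

Several questions remain. We have not minimized the number of players, and we do not know whether robustness is decidable for two. Our games are also not generic, since labels are payoff ties and the contagion sits exactly at its threshold. Whether undecidability persists under small changes of the payoffs is open. Finally, the reduction shows that non-robustness is not recursively enumerable, but it does not settle whether robustness is. A positive answer would mean that the known sufficient conditions extend to an effective infinite hierarchy that captures every robust equilibrium.

\end{document}
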